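# The Magnetic Isoperimetric Inequality for Higher Eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős proved that the disk minimizes the first eigenvalue of the Dirichlet Laplacian with a constant magnetic field among planar domains of given area. We prove that, among simply connected domains, the disk minimizes the $k$-th eigenvalue, for every $k$, as soon as the domain carries at least $k$ flux quanta. This confirms Baur's conjecture for such domains. The inequality comes with a remainder term, explicit in $k$ and the flux, which makes the disk the only minimizer above the threshold. The threshold is sharp for every $k\ge2$, and simple connectivity cannot be dropped for any $k\ge 3$.

## 1. Introduction

The Faber–Krahn inequality says that the disk minimizes the first Dirichlet eigenvalue among planar domains of given area. Higher eigenvalues behave very differently. The second is minimized by two equal disks, no minimizer has been identified for any $k\geq3$, and the disk is known not to be one for $k\ge4$ [5].

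Erdős [7] extended the Faber–Krahn inequality to a constant magnetic field, and Ghanta, Junge and Morin [10] proved that his inequality is stable. These results concern the ground state. Baur [2] minimized the first seven magnetic eigenvalues numerically and found that the minimizer of the $k$-th one is a disk once the flux exceeds $k$. We refer to this statement, for all $k$, as Baur's conjecture. Lotoreichik and Morin [12] proved an asymptotic version: a simply connected domain that beats the disk must have small asymmetry when the field is strong.

We prove the conjecture for simply connected domains, with the exact threshold, and we establish stability. We also show that the conjecture fails for $k\ge3$ if holes are allowed.

A rearrangement of the eigenfunction cannot give such a result, because it forgets the index $k$. Our proof first converts the index into a winding number, which a level set argument can detect.

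## 2. Statement of Problem and Main Result

Let $\Omega\subset\mathbb R^2\simeq\mathbb C$ be a domain of finite area, let $B>0$, and let $\alpha=\frac B2(-x_2,x_1)$. The Dirichlet eigenvalues of $(-i\nabla-\alpha)^2$, counted with multiplicity, are
$$
\lambda_k(B,\Omega):=\inf_{\substack{W\subset C_c^\infty(\Omega)\\ \dim W=k}}\ \max_{u\in W\setminus\{0\}}\frac{\int_\Omega|(-i\nabla-\alpha)u|^2dx}{\int_\Omega|u|^2dx}.
$$
We write $D_R$ for the centered disk with $|D_R|=|\Omega|$, and
$$
\Phi:=\frac{B|\Omega|}{2\pi}=\frac{BR^2}{2}
$$
for the number of flux quanta through $\Omega$.

**Definition.** The Fraenkel asymmetry of $\Omega$ is
$$
\mathcal A(\Omega):=\inf_{x_0\in\mathbb R^2}\frac{|\Omega\,\Delta\,(x_0+D_R)|}{2|\Omega|}\in[0,1].
$$

Our main result requires no regularity of the boundary.

**Theorem 2.1.** *Let $k\geq1$, and let $\Omega$ be a simply connected domain of finite area with $\Phi\ge k$. Then*
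$$
\lambda_k(B,\Omega)\ge\lambda_k(B,D_R).\tag{2.1}
$$
*More precisely, there is a universal constant $c>0$ such that*
$$
\lambda_k(B,\Omega)-B\ \ge\ \big(\lambda_k(B,D_R)-B\big)\Big(1+c\,\frac{\Phi-k}{k\,\Phi^2}\,\mathcal A(\Omega)^4\Big).\tag{2.2}
$$
*If $\Phi>k$, equality holds in (2.1) if and only if $\Omega$ is a disk.*

**Remark 2.2.** The condition $\Phi\geq k$ turns out to be equivalent to $\lambda_k(B,D_R)\le3B$. So every eigenvalue of the disk up to the second Landau level is minimal. In particular the disk minimizes $\lambda_1+\dots+\lambda_k$, the energy of $k$ free fermions, among simply connected domains whenever the filling factor $k/\Phi$ is at most one.

Both hypotheses of Theorem 2.1 are needed.

**Theorem 2.3.**

1. *For every $k\ge2$ there is a simply connected domain $\Omega$ with analytic boundary, not a disk, with the following properties. When $B$ is such that $\Phi=k$, we have $\lambda_k(B,\Omega)=\lambda_k(B,D_R)=3B$. When $\Phi<k$ is close enough to $k$, we have $\lambda_k(B,\Omega)<\lambda_k(B,D_R)$.*
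2. *For every $k\ge3$ and all $B,R$ with $\Phi\ge k$, there is an annulus $\Omega$ of area $\pi R^2$ with $\lambda_k(B,\Omega)<\lambda_k(B,D_R)$.*

For $k=1$, inequality (2.1) is Erdős' theorem, which holds for all domains and all fields. In that case the stability estimate of [10] has the better exponent $10/3$, and we do not expect our exponent $4$ to be optimal. For $k\ge2$, to our knowledge, (2.1) was not known for the class of simply connected domains at any field strength. The strong-field asymptotics in [1], [4] treat one domain at a time, and the estimate of [12] does not exclude competitors close to the disk. We leave open whether (2.1) holds for $k=2$ on multiply connected domains.

The proof uses the standard factorization of the magnetic Laplacian. With $z=x_1+ix_2$ and $\varphi=B|z|^2/4$, put
$$
L:=2e^{-\varphi}\,\partial_{\bar z}\,e^{\varphi},\qquad L^*:=-2e^{\varphi}\,\partial_z\,e^{-\varphi}.
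$$
These are formal adjoints, and
$$
(-i\nabla-\alpha)^2=L^*L+B,\qquad LL^*=L^*L+2B.\tag{2.3}
$$

There are two steps. In Proposition 3.1 we apply $L$ to the first $k$ eigenfunctions and add the kernel of $L^*$. The resulting space, slightly perturbed, contains a function that has modulus one on the boundary and winds at least $k$ times. We find it by applying the Borsuk–Ulam theorem to a sphere of Blaschke products, a device due to Fisher and Micchelli [8] in the theory of $n$-widths. This is where simple connectivity enters. The same hypothesis appears in recent work of Wang on Pólya's inequality, cited in [3]; we have not seen that work and do not use it.

In Proposition 4.1 we give a sharp lower bound for $\int|L^*v|^2$ for every function $v$ with such boundary values. As in [7] and [10], we combine the coarea formula with Stokes' theorem. Here the relevant level sets surround the zeros of $v$, so the winding number appears in the flux. As in [10], the remainder comes from the quantitative isoperimetric inequality of Fusco, Maggi and Pratelli [9], and we pass from the level sets to the domain by an idea of Hansen and Nadirashvili [11].

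**Theorem 2.4** ([9]). *There is a universal constant $c_0>0$ such that the perimeter of every bounded open set $U\subset\mathbb R^2$ with smooth boundary satisfies*
$$
\mathcal P(U)\ge2\sqrt{\pi|U|}\,\big(1+c_0\mathcal A(U)^2\big).
$$

Since $t^2\lambda_k(B,t\Omega)=\lambda_k(t^2B,\Omega)$, while $\Phi$ and $\mathcal A$ are unchanged by this scaling, we may assume $B=2\pi$ whenever convenient. Then $\Phi=|\Omega|$.

# Part 1. The Inequality

In this part we prove (2.1) and (2.2). They follow by comparing Propositions 3.1 and 4.1.

## 3. From the Index to a Winding Number

**Definition.** A pair $(\omega,v)$ is *$k$-admissible* in $\Omega$ if:

- $\omega$ is a smooth, bounded, simply connected domain with $\overline\omega\subset\Omega$;
- $v\in C^\infty(\overline\omega;\mathbb C)$ and $|v|=1$ on $\partial\omega$;
- the winding number of $v$ along the positively oriented curve $\partial\omega$ is at least $k$.

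**Proposition 3.1.** *Let $\Omega$ be a simply connected domain of finite area, let $0<E\le2B$, and suppose that $\lambda_k(B,\Omega)<B+E$. Then there is a $k$-admissible pair $(\omega,v)$ with*
$$
\int_\omega|L^*v|^2dx<E\int_\omega|v|^2dx.\tag{3.1}
$$

### 3.1. The Proof of Proposition 3.1

Let $\mathbb D$ be the unit disk. A Blaschke product of degree $m$ is holomorphic near $\overline{\mathbb D}$, has modulus one on $\partial\mathbb D$, and has $m$ zeros in $\mathbb D$. Its winding number on $\partial\mathbb D$ is $m$. The following lemma is known (see [8]). We give a short proof by Schur's algorithm.

**Lemma 3.2.** *For each $m\ge0$ there is a map $x\mapsto b_x$ from the unit sphere $S^{2m+1}\subset\mathbb C^{m+1}$ to the Blaschke products of degree at most $m$ which satisfies $b_{-x}=-b_x$ and is continuous for locally uniform convergence in $\mathbb D$.*

*Proof.* For $m=0$ let $b_x$ be the constant $x$. For $m\ge1$ write $x=(a,\sqrt{1-|a|^2}\,y)$ with $y\in S^{2m-1}$, and define
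$$
b_x(\zeta):=\frac{a+\zeta b_y(\zeta)}{1+\bar a\,\zeta b_y(\zeta)}.
$$
If $|a|<1$, this is a Blaschke product of degree $\deg b_y+1$. Moreover
$$
|b_x(\zeta)-a|\le\frac{1-|a|^2}{1-|\zeta|}.
$$
So for $|a|=1$ the function $b_x=a$ does not depend on $y$, and the map is continuous at these points too. Replacing $(a,y)$ by $(-a,-y)$ changes the sign of $b_x$. ∎

*Proof of Proposition 3.1.* Exhaust $\Omega$ by the images of the disks $r\mathbb D$, $r<1$, under a Riemann map. By the definition of $\lambda_k$, one of these images $\omega$ satisfies $\lambda_k(B,\omega)<B+E$. It comes with a conformal map $\zeta:\omega\to\mathbb D$ that extends to a diffeomorphism of the closures. We use $\zeta$ to identify $\partial\omega$ with the unit circle. Norms in this proof are those of $L^2(\omega)$.

*Step 1: a large space on which (3.1) holds.* Let $u_1,\dots,u_k\in C^\infty(\overline\omega)$ be orthonormal Dirichlet eigenfunctions for the first $k$ eigenvalues of $\omega$. By (2.3),
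$$
L^*Lu_j=E_ju_j,\qquad E_j:=\lambda_j(B,\omega)-B=\|Lu_j\|^2<E.
$$
Here $E_j>0$, since otherwise $e^\varphi u_j$ would be holomorphic and zero on $\partial\omega$. The functions $f_j:=E_j^{-1/2}Lu_j$ are orthonormal, and $L^*f_j=E_j^{1/2}u_j$. Put
$$
V:=\operatorname{span}\{f_1,\dots,f_k\},\qquad K:=\{h\in C^\infty(\overline\omega):L^*h=0\}.
$$
Since $u_j$ vanishes on $\partial\omega$, integration by parts gives $V\perp K$. Hence, for $f\in V$ and $h\in K$,
$$
\|L^*(f+h)\|\le E_k^{1/2}\|f\|,\qquad\|f+h\|\ge\|f\|.\tag{3.2}
$$

*Step 2: boundary values of $K$.* Let $\psi$ be holomorphic in $\omega$ and smooth on $\overline\omega$, with $\operatorname{Re}\psi=\varphi$ on $\partial\omega$. Set $\eta:=e^{\varphi-\bar\psi}$. On $\partial\omega$ this function has modulus one and winding number zero. If $G$ is holomorphic near $\overline{\mathbb D}$, then $\eta\,\overline{G(\zeta)}\in K$. Thus:

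(∗) If $g$ is real analytic on the unit circle and its Fourier coefficients satisfy $\hat g(j)=0$ for all $j\ge1$, then $\eta g$ is the boundary value of an element of $K$.

*Step 3: truncation.* For $f\in V$ let $g_f:=(f/\eta)|_{\partial\omega}$, and let $g_f^N$ be its Fourier sum over the frequencies $|j|\le N$. Fix a smooth function $\chi$ on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$, and put
$$
f^N:=f+\eta\,\chi(|\zeta|)\,(g_f^N-g_f)(\zeta/|\zeta|).
$$
Then $f^N=\eta g_f^N$ on $\partial\omega$. Since $V$ is a finite-dimensional space of smooth functions,
$$
\|f^N-f\|+\|L^*(f^N-f)\|\le\delta_N\|f\|,\qquad\delta_N\to0.
$$
By (3.2),
$$
\|L^*(f^N+h)\|\le(E_k^{1/2}+\delta_N)\|f\|,\qquad \|f^N+h\|\ge(1-\delta_N)\|f\|.
$$
As $E_k<E$, we can fix $N\ge k$ so large that
$$
\|L^*(f^N+h)\|^2<E\|f^N+h\|^2\quad\text{for all }(f,h)\in (V\times K)\setminus\{(0,0)\}.\tag{3.3}
$$
For $f=0$ this holds because the left side vanishes.

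Define $\Pi g:=(\hat g(1),\dots,\hat g(N))\in\mathbb C^N$. We claim that the linear map $f\mapsto\Pi g_f^N$ is injective on $V$. If $\Pi g_f^N=0$, then by (∗) there is $h\in K$ such that $w:=f^N+h$ vanishes on $\partial\omega$. By (2.3),
$$
\|L^*w\|^2=\|Lw\|^2+2B\|w\|^2\ge E\|w\|^2,
$$
and (3.3) forces $f=0$. So $Y:=\{\Pi g_f^N:f\in V\}$ has complex dimension $k$.

*Step 4: the Borsuk–Ulam theorem.* Let $m:=N-k$, and consider
$$
S^{2m+1}\to\mathbb C^N/Y\simeq\mathbb R^{2m},\qquad x\mapsto\Pi\big(\zeta^N\overline{b_x}\big)+Y.
$$
The entries of $\Pi(\zeta^N\overline{b_x})$ are the conjugates of the first $N$ Taylor coefficients of $b_x$. By Lemma 3.2 the map is continuous and odd, so it has a zero $x$. Thus $\Pi(\zeta^N\overline{b_x})=\Pi g_f^N$ for some $f\in V$.

Neither $\zeta^N\overline{b_x}$ nor $g_f^N$ has a frequency above $N$, so (∗) applies to their difference. We obtain $h\in K$ such that
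$$
v:=f^N+h=\eta\,\zeta^N\,\overline{b_x(\zeta)}\quad\text{on }\partial\omega.
$$
This boundary value has modulus one and winding number $N-\deg b_x\ge k$. In particular $v\neq0$, and (3.1) follows from (3.3). ∎

## 4. The Level Set Inequality

In this section $B=2\pi$, so that $\Phi=|\Omega|\geq k$. We write $\mathcal A:=\mathcal A(\Omega)$.

Let $M$ be Kummer's function, and fix any $\nu\in(0,1]$ with $M(-\nu,k,\Phi)=0$. By Lemma A.1 such a number exists, and
$$
\lambda_k(B,D_R)\le B(1+2\nu).\tag{4.1}
$$

**Proposition 4.1.** *There is a universal constant $c\in(0,1)$ such that every $k$-admissible pair $(\omega,v)$ in $\Omega$ satisfies*
$$
\int_\omega|L^*v|^2dx\ge2B\nu(1+\varepsilon)\int_\omega|v|^2dx,\qquad\varepsilon:=c\,\frac{1-\nu}{k\Phi}\,\mathcal A^4.\tag{4.2}
$$

Since $\varepsilon\le1-\nu$, we have
$$
\nu(1+\varepsilon)\le\nu(2-\nu)\le1.\tag{4.3}
$$

### 4.1. The Proof of Proposition 4.1

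Let $n\ge k$ be the winding number of $v$, and let $\rho:=|v|$. Since $n\ne0$, the function $v$ has a zero, so $\rho$ takes every value in $[0,\max\rho]$. By Sard's theorem almost every $\tau\in(0,\max\rho)\setminus\{1\}$ is a regular value. For such $\tau$, the set $\{\rho=\tau\}$ is a nonempty finite union of smooth closed curves inside $\omega$. Put
$$
s(\tau):=|\{\rho<\tau\}|,\qquad J(\tau):=\int_{\{\rho=\tau\}}|\nabla\rho|>0.
$$

We begin by expressing the energy through these quantities.

**Lemma 4.2.** *With $F(\tau):=2\pi(n-s(\tau))$ for $0<\tau<1$,*
$$
\int_\omega|L^*v|^2dx\ge\int_0^1\frac{(J+\tau F)^2}{J}\,d\tau+4\pi\int_\omega(\rho^2-1)_+\,dx.
$$

*Proof.* Where $\rho>0$, write locally $v=\rho e^{i\theta}$. The vector fields $w:=\nabla\theta-\alpha$ and $X:=(w_2,-w_1)$ are well defined on this set. Since $-L^*=(\partial_1-i\alpha_1)-i(\partial_2-i\alpha_2)$, we have
$$
|L^*v|^2=|\nabla\rho+\rho X|^2,\qquad\operatorname{div}X=-B=-2\pi.
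$$
Let $e:=\nabla\rho/|\nabla\rho|$ and $\widetilde F(\tau):=\int_{\{\rho=\tau\}}X\cdot e$. We keep only the component along $e$, and then use the coarea formula and the Cauchy–Schwarz inequality:
$$
\int_\omega|L^*v|^2dx\ge\int_0^{\max\rho}d\tau\int_{\{\rho=\tau\}}\frac{(|\nabla\rho|+\tau X\cdot e)^2}{|\nabla\rho|}\ge\int_0^{\max\rho}\frac{(J+\tau\widetilde F)^2}{J}\,d\tau.
$$

For $\tau<1$, the number $\widetilde F(\tau)$ is the circulation of $w$ along the oriented boundary of $\{\rho<\tau\}$. The form $d\theta$ is smooth and closed on $\overline\omega\setminus\{\rho<\tau\}$, so its circulation equals that along $\partial\omega$, namely $2\pi n$. The circulation of $\alpha$ is $2\pi s(\tau)$. Hence $\widetilde F=F$.

For $\tau>1$, the set $\{\rho>\tau\}$ has compact closure in $\omega$, contains no zero of $v$, and has outer normal $-e$. The divergence theorem gives $\widetilde F(\tau)=2\pi|\{\rho>\tau\}|$. Since $(J+\tau\widetilde F)^2\ge4J\tau\widetilde F$, these levels contribute at least
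$$
8\pi\int_1^\infty\tau\,|\{\rho>\tau\}|\,d\tau=4\pi\int_\omega(\rho^2-1)_+dx.\qquad∎
$$

Next we apply the isoperimetric inequality. Set
$$
c_1:=\frac{c_0}{4+c_0},\qquad t_0:=\Phi-\frac{\mathcal A}8,\qquad\beta(t):=c_1\mathcal A^2\,\mathbf 1_{\{t\ge t_0\}}\in[0,1).
$$

**Lemma 4.3.** *For almost every $\tau\in(0,1)$,*
$$
\frac1{J(\tau)}\le\big(1-\beta(s(\tau))\big)\frac{s'(\tau)}{4\pi s(\tau)}.
$$

*Proof.* Let $U:=\{\rho<\tau\}\subset\Omega$. The coarea formula gives $s'(\tau)\ge\int_{\{\rho=\tau\}}|\nabla\rho|^{-1}$ almost everywhere, because the critical set contributes a nondecreasing term to $s$. By the Cauchy–Schwarz inequality and Theorem 2.4,
$$
Js'\ge\mathcal P(U)^2\ge4\pi s\,\big(1+c_0\mathcal A(U)^2\big).
$$
This proves the lemma when $s<t_0$.

For concentric disks $D'\subset D''$ with $|D'|=|U|$ and $|D''|=|\Omega|$, we have $|\Omega\Delta D''|\le|U\Delta D'|+2(\Phi-s)$. So if $s\ge t_0$, then
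$$
\mathcal A(U)\ge\mathcal A-\frac{\Phi-s}{\Phi}\ge\frac{\mathcal A}2.
$$
It remains to note that $(1+c_0\mathcal A^2/4)^{-1}\le1-c_1\mathcal A^2$. ∎

The disk enters through two continuous functions $p,\gamma\geq0$ on $[0,\Phi]$, built from its eigenfunction in Lemma A.2. With $g:=p\gamma$, they satisfy
$$
p(t)-k+t=t\gamma(t),\qquad p(t)=\nu(\Phi-t)+\int_t^\Phi g,\tag{4.4}
$$
$$
p(t)\le k,\qquad g(t)\ge\frac{\nu(1-\nu)}{k+1}\,(\Phi-t).\tag{4.5}
$$

*Proof of Proposition 4.1.* *Step 1: the sharp inequality.* For $\tau\in(0,1)$ put $P(\tau):=4\pi p(s(\tau))\ge0$. Completing the square gives
$$
\frac{(J+\tau F)^2}{J}=\frac{(J+\tau F-\tau P)^2}{J}+2\tau P-\tau^2\,\frac{P(P-2F)}{J}.
$$
Since $n\ge k$, the first identity in (4.4) gives
$$
P-2F=4\pi\big(p(s)-n+s\big)\le4\pi s\gamma(s).
$$
Therefore $P(P-2F)\le16\pi^2s\,g(s)$. The right side is nonnegative, so Lemma 4.3 yields
$$
\frac{(J+\tau F)^2}{J}\ge\frac{(J+\tau F-\tau P)^2}{J}+8\pi\tau\,p(s)-4\pi\tau^2\big(1-\beta(s)\big)g(s)\,s'.\tag{4.6}
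$$

To integrate this, define $T(t):=\sup\{\tau\in(0,1):s(\tau)\le t\}$, with $\sup\emptyset=0$. We use the second identity in (4.4), Fubini's theorem, and the bound $\Phi-s(\tau)\ge|\{\rho\ge\tau\}|$ to get
$$
\int_0^12\tau\,p(s(\tau))\,d\tau\ge\nu\int_\omega\min(\rho^2,1)\,dx+\int_0^\Phi g\,T^2dt.\tag{4.7}
$$
Since $s$ is nondecreasing, the image of the measure $s'(\tau)d\tau$ under $s$ gives each interval at most its length. It is therefore dominated by Lebesgue measure. As $\tau\le T(s(\tau))$, it follows that
$$
\int_0^1\tau^2\big(1-\beta(s)\big)g(s)\,s'\,d\tau\le\int_0^\Phi(1-\beta)\,g\,T^2dt.\tag{4.8}
$$
Combining Lemma 4.2 with (4.6)–(4.8), we obtain
$$
\int_\omega|L^*v|^2dx\ge4\pi\nu\int_\omega\min(\rho^2,1)\,dx+4\pi\int_\omega(\rho^2-1)_+dx+\mathcal R_1+\mathcal R_2,\tag{4.9}
$$
where
$$
\mathcal R_1:=\int_0^1\frac{(J+\tau F-\tau P)^2}{J}\,d\tau\geq0,\qquad\mathcal R_2:=4\pi c_1\mathcal A^2\int_{t_0}^\Phi g\,T^2dt\geq0.
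$$
Since $\nu\le1$, this already proves (4.2) with $\varepsilon$ replaced by $0$.

*Step 2: the remainder.* Let $c:=c_1/1024$. We claim that
$$
\mathcal R_1+\mathcal R_2\ge4\pi c\,\frac{\nu(1-\nu)}{k}\,\mathcal A^4=4\pi\nu\varepsilon\Phi.\tag{4.10}
$$

Suppose first that $T(t_0)\ge\frac12$. Then $T\ge\frac12$ on $[t_0,\Phi]$, and (4.5) gives
$$
\mathcal R_2\ge4\pi c_1\mathcal A^2\cdot\frac14\cdot\frac{\nu(1-\nu)}{2k}\cdot\frac{\mathcal A^2}{128}.
$$
This is (4.10).

Suppose now that $T(t_0)<\frac12$. Then $s(\tau)>t_0\ge\frac78\Phi$ for $\frac12<\tau<1$. By Lemma 4.3,
$$
\ell:=\int_{1/2}^1\frac{d\tau}{J}\le\frac{\Phi-t_0}{4\pi t_0}\le\frac1{28\pi\Phi}.
$$
Also $P-F\le4\pi k-2\pi k+2\pi\Phi\le4\pi\Phi$. We integrate the identity
$$
1=\frac{J+\tau F-\tau P}{J}+\frac{\tau(P-F)}{J}
$$
over $(\frac12,1)$ and use the Cauchy–Schwarz inequality:
$$
\frac12\le\sqrt{\mathcal R_1\ell}+4\pi\Phi\ell\le\sqrt{\mathcal R_1\ell}+\frac17.
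$$
Hence $\mathcal R_1\ge(5/14)^2\cdot28\pi\Phi\ge1\ge4\pi c$, and (4.10) holds again.

Finally, $\Phi\ge\int_\omega\min(\rho^2,1)\,dx$. So (4.9), (4.10) and (4.3) give
$$
\int_\omega|L^*v|^2dx\ge4\pi\nu(1+\varepsilon)\int_\omega\big(\min(\rho^2,1)+(\rho^2-1)_+\big)dx=2B\nu(1+\varepsilon)\int_\omega|v|^2dx.\qquad∎
$$

We can now put the two propositions together.

**Corollary 4.4.** *Inequalities (2.1) and (2.2) hold. Moreover, for $\Phi\geq k$ the equation $M(-\nu,k,\Phi)=0$ has exactly one root $\nu_k\in(0,1]$, and*
$$
\lambda_k(B,D_R)=B(1+2\nu_k).\tag{4.11}
$$
*In particular $\lambda_k(B,D_R)=3B$ when $\Phi=k$.*

*Proof.* Let $E:=2B\nu(1+\varepsilon)$. By (4.3), $0<E\le2B$. If $\lambda_k(B,\Omega)<B+E$, then Proposition 3.1 produces a pair that contradicts Proposition 4.1. Thus
$$
\lambda_k(B,\Omega)-B\ge2B\nu(1+\varepsilon).
$$
Taking $\Omega=D_R$ and using (4.1), we find $\lambda_k(B,D_R)=B(1+2\nu)$. This holds for every root $\nu\in(0,1]$, so the root is unique. When $\Phi=k$ it equals $1$, because $M(-1,k,\Phi)=1-\Phi/k$.

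Lemma A.2 gives $1-\nu\ge(\Phi-k)/\Phi$. Inserting this into $\varepsilon$ proves (2.2), and hence (2.1). ∎

# Part 2. Equality and Sharpness

In this part we complete the proof of Theorem 2.1 and prove Theorem 2.3.

## 5. The Case of Equality

We use a standard consequence of the min-max principle. Let $\Omega\subset\Omega'$ be bounded domains with the same $k$-th eigenvalue. Some nonzero combination of the first $k$ eigenfunctions of $\Omega$ is orthogonal to the first $k-1$ eigenfunctions of $\Omega'$. Its Rayleigh quotient is at most $\lambda_k(B,\Omega')$. Therefore:

(∗∗) Some eigenfunction of $\Omega'$ with eigenvalue $\lambda_k(B,\Omega')$ belongs to $H_0^1(\Omega)$.

Eigenfunctions are real analytic, so (∗∗) shows that $\lambda_k(B,D_R)$ is strictly decreasing in $R$. Together with Corollary 4.4, this proves the equivalence stated in Remark 2.2.

**Lemma 5.1.** *If $\Phi\ge k$, then $\lambda_k(B,D_R)$ is simple, and its eigenfunction has no zero in $D_R\setminus\{0\}$.*

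*Proof.* By Lemma A.1 and (4.11), the eigenvalues $\lambda_j(B,D_R)$ with $j\le\Phi$ are strictly increasing in $j$. If $k+1>\Phi$, then $\lambda_{k+1}(B,D_R)>3B\ge\lambda_k(B,D_R)$. So $\lambda_k(B,D_R)$ is simple in either case. Its eigenfunction is (A.2) with $j=k$ and $\nu=\nu_k$, and $M(-\nu_k,k,\cdot)$ is positive on $[0,\Phi)$ by Lemma A.2. ∎

Now let $\Phi>k$, and suppose that equality holds in (2.1). By (2.2), $\mathcal A(\Omega)=0$. After a translation, $\Omega$ agrees with $D_R$ up to a null set. Since $\Omega$ is open, $\Omega\subset D_R$.

By (∗∗), the eigenfunction in Lemma 5.1 lies in $H^1_0(\Omega)$, so it vanishes quasi-everywhere on $D_R\setminus\Omega$. Hence $D_R\setminus\Omega$ has zero capacity. On the other hand, the complement of $\Omega$ in the Riemann sphere is connected. If $D_R\setminus\Omega$ were nonempty, it would contain a nondegenerate continuum, which has positive capacity. Thus $\Omega=D_R$, and Theorem 2.1 is proved. ∎

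## 6. The Flux Threshold

We prove Theorem 2.3(1). Let $k\ge2$, $B=2\pi$ and $\pi R^2=k$. For small $a>0$, the map
$$
f_a(\zeta):=\frac{r_a\,\zeta}{1-a\zeta^k}
$$
is univalent near $\overline{\mathbb D}$. Choose $r_a>0$ so that $\Omega_a:=f_a(\mathbb D)$ has area $k$. This domain is not a disk, since $f_a$ is not a Möbius map.

As $a\to0$, the domain $\Omega_a$ lies between two centered disks whose radii tend to $R$. Its eigenvalues therefore converge to those of $D_R$. By Corollary 4.4 and Lemma 5.1, we can fix $a>0$ such that
$$
\lambda_{k-1}(B,\Omega_a)<3B<\lambda_{k+1}(B,\Omega_a).\tag{6.1}
$$

**Lemma 6.1.** *We have $\lambda_k(B,\Omega_a)=3B$.*

*Proof.* By (6.1) it suffices to show that $3B$ is an eigenvalue. We use the Schwarz function of $\Omega_a$ (see [6]), defined by
$$
S(f_a(\zeta)):=f_a(1/\zeta)=\frac{r_a\,\zeta^{k-1}}{\zeta^k-a}.
$$
It is meromorphic near $\overline{\Omega_a}$, equals $\bar z$ on $\partial\Omega_a$, and has $k$ simple poles. The form $S\,dz$ is invariant under rotation by $2\pi/k$, so the residues are all equal. Their sum is
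$$
\frac1{2\pi i}\oint_{\partial\Omega_a}\bar z\,dz=\frac k\pi.
$$
Thus $\pi S$ has residue $1$ at each pole. Consequently there is a holomorphic function $G\not\equiv0$ near $\overline{\Omega_a}$ with $G'=\pi SG$. Since $2\varphi=\pi|z|^2$, the smooth function
$$
u:=L^*(Ge^{-\varphi})=2(\pi\bar zG-G')e^{-\varphi}=2\pi(\bar z-S)\,Ge^{-\varphi}
$$
vanishes on $\partial\Omega_a$. It is not identically zero, because $\bar z$ is not meromorphic. Finally $L(Ge^{-\varphi})=0$, so (2.3) gives $L^*Lu=2Bu$, that is, $(-i\nabla-\alpha)^2u=3Bu$. ∎

Now keep the two domains fixed and let the field vary. Set
$$
\delta(B):=\lambda_k(B,\Omega_a)-\lambda_k(B,D_R).
$$
At $B=2\pi$ both eigenvalues are simple and equal. So $\delta(2\pi)=0$, and $\delta$ is differentiable there by analytic perturbation theory.

For $B$ slightly above $2\pi$, inequality (2.2) gives $\delta(B)\ge c'(B-2\pi)$ with some $c'>0$, because $\mathcal A(\Omega_a)>0$. Hence $\delta'(2\pi)>0$, and $\delta(B)<0$ for $B$ slightly below $2\pi$. This proves Theorem 2.3(1). It also shows that the factor $\Phi-k$ in (2.2) has the right order at the threshold. ∎

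## 7. Domains with a Hole

We prove Theorem 2.3(2). Let $k\ge3$ and $\Phi\ge k$. For small $r>0$ consider the annulus
$$
\Omega_r:=\{r<|z|<R_r\},\qquad R_r^2:=R^2+r^2,
$$
which has area $\pi R^2$. We construct trial functions in $H_0^1(\Omega_r)$ with angular momenta $0,\dots,k-1$. Such functions are orthogonal both in $L^2$ and for the quadratic form. So it suffices that each has Rayleigh quotient below $\lambda_k(B,D_R)$.

For $j<k$, multiply the $j$-th eigenfunction (A.2) of $D_R$ by a radial logarithmic cutoff that vanishes for $|z|\le r$ and equals one for $|z|\geq\sqrt r$. As $r\to0$, the Rayleigh quotient tends to $\lambda_j(B,D_R)<\lambda_k(B,D_R)$.

For $j=k$, first note that $\nu_k$ is a differentiable, nonincreasing function of $\Phi\in[k,\infty)$, by (4.11) and Lemma 5.1. Differentiating $M(-\nu_k,k,\Phi)=0$ and using $\partial_tM<0$ (Lemma A.2) shows that $\nu_k'\ne0$. Hence, for small $r$ and some $c''>0$,
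$$
\lambda_k(B,D_{R_r})\le\lambda_k(B,D_R)-c''r^2.
$$
The $k$-th eigenfunction of $D_{R_r}$ is $O(|z|^{k-1})$ and its gradient is $O(|z|^{k-2})$, uniformly in small $r$. Cutting it off radially between $|z|=r$ and $|z|=2r$ changes its Rayleigh quotient by $O(r^{2k-2})$. Since $k\ge3$, this is $o(r^2)$. Thus $\lambda_k(B,\Omega_r)<\lambda_k(B,D_R)$ for small $r$. ∎

## Appendix A. Eigenfunctions on the Disk

For an integer $j\ge1$, Kummer's function
$$
M(t)=M(-\nu,j,t):=\sum_{l\ge0}\frac{(-\nu)_l}{(j)_l}\frac{t^l}{l!},\qquad(a)_l:=a(a+1)\cdots(a+l-1),
$$
solves
$$
tM''+(j-t)M'+\nu M=0.\tag{A.1}
$$
For $0<\nu\le1$, the coefficients with $l\ge1$ are nonpositive, and the one with $l=1$ is negative. The description of the spectrum of the disk by these functions is classical; see [4].

**Lemma A.1.** *Let $\Phi=BR^2/2\ge k$. Then there is $\nu\in(0,1]$ with $M(-\nu,k,\Phi)=0$. For any such $\nu$ and each $1\le j<k$, there is $\nu_j\in(0,\nu)$ with $M(-\nu_j,j,\Phi)=0$. Moreover $\lambda_k(B,D_R)\le B(1+2\nu)$.*

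*Proof.* We have $M(0,j,\Phi)=1$ for every $j$, and $M(-1,k,\Phi)=1-\Phi/k\le0$. So $\nu$ exists by continuity. For $j<k$, the signs of the coefficients give $M(-\nu,j,\Phi)<M(-\nu,k,\Phi)=0$, so $\nu_j$ exists as well.

For any $j$ and $\nu$, put
$$
u:=z^{j-1}e^{-\varphi}M(-\nu,j,t),\qquad t:=B|z|^2/2.\tag{A.2}
$$
Then $Lu=Bz^je^{-\varphi}M'(t)$, and by (A.1),
$$
L^*Lu=-2Bz^{j-1}e^{-\varphi}\big(tM''+(j-t)M'\big)=2B\nu\,u.
$$
The roots found above therefore give $k$ Dirichlet eigenfunctions on $D_R$ with distinct angular momenta and with eigenvalues at most $B(1+2\nu)$. ∎

**Lemma A.2.** *Let $\nu\in(0,1]$ and $M:=M(-\nu,k,\cdot)$, and suppose that $M(\Phi)=0$. Then $M'<0$ on $[0,\Phi]$ and $M>0$ on $[0,\Phi)$. The functions*
$$
p:=-\nu\frac{M}{M'},\qquad\gamma:=\frac{M''}{M'}
$$
*are nonnegative on $[0,\Phi]$ and satisfy (4.4) and (4.5). Moreover $\nu\le k/\Phi$.*

*Proof.* Write $-M'(t)=\sum_{l\ge0}a_lt^l/l!$. Then $a_0=\nu/k>0$ and
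$$
a_{l+1}=\frac{l+1-\nu}{l+1+k}\,a_l\ge\frac{1-\nu}{k+1}\,a_l\ge0.
$$
Hence $M'<0$ and $\gamma\ge\frac{1-\nu}{k+1}$. Since $M$ decreases to $M(\Phi)=0$, it is positive on $[0,\Phi)$. So $p\ge0$, with $p(0)=k$ and $p(\Phi)=0$.

Dividing (A.1) by $M'$ gives $t\gamma+k-t-p=0$, the first identity in (4.4). Differentiating $p$ gives
$$
p'=-\nu-p\gamma,
$$
and integrating from $t$ to $\Phi$ gives the second. In particular $p$ is decreasing and $p(t)\ge\nu(\Phi-t)$. This proves (4.5), and at $t=0$ it gives $k\ge\nu\Phi$. ∎

## References

[1] J.-M. Barbaroux, L. Le Treust, N. Raymond and E. Stockmeyer, *On the semiclassical spectrum of the Dirichlet–Pauli operator*, J. Eur. Math. Soc. 23 (2021).

[2] M. Baur, *Numerical optimization of eigenvalues of the planar magnetic Dirichlet Laplacian with constant magnetic field*, arXiv:2412.06533.

[3] M. Baur, *Exact eigenvalue counts for the disk*, arXiv:2611.38739.

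[4] M. Baur and T. Weidl, *Eigenvalues of the magnetic Dirichlet Laplacian with constant magnetic field on disks in the strong field limit*, Anal. Math. Phys. 15 (2025), Paper no. 9.

[5] A. Berger, *The eigenvalues of the Laplacian with Dirichlet boundary condition in $\mathbb R^2$ are almost never minimized by disks*, Ann. Global Anal. Geom. 47 (2015).

[6] P. J. Davis, *The Schwarz Function and Its Applications*, Carus Mathematical Monographs 17, 1974.

[7] L. Erdős, *Rayleigh-type isoperimetric inequality with a homogeneous magnetic field*, Calc. Var. Partial Differential Equations 4 (1996), 283–292.

[8] S. D. Fisher and C. A. Micchelli, *The $n$-width of sets of analytic functions*, Duke Math. J. 47 (1980), 789–801.

[9] N. Fusco, F. Maggi and A. Pratelli, *The sharp quantitative isoperimetric inequality*, Ann. of Math. 168 (2008), 941–980.

[10] R. Ghanta, L. Junge and L. Morin, *Quantitative magnetic isoperimetric inequality*, arXiv:2305.07431.

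[11] W. Hansen and N. Nadirashvili, *Isoperimetric inequalities in potential theory*, Potential Anal. 3 (1994), 1–14.

[12] V. Lotoreichik and L. Morin, *On shape optimization with large magnetic fields in two dimensions*, arXiv:2509.08412.
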